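\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\E}{\mathbb E}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\pk}{\mathfrak p}
\newcommand{\hf}{\tfrac12}

\title{The fifth moment of modular $L$-functions with all its swap terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We evaluate the fifth moment of the $L$-functions of level one cusp forms, on average over the weight, with an error that tends to zero. The result is unconditional, allows five independent shifts, and confirms each of the 32 terms in the recipe of Conrey, Farmer, Keating, Rubinstein and Snaith. It also gives the average of the associated Dirichlet polynomials of every length.
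\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

Central values of modular $L$-functions carry deep arithmetic information, and moments are the main analytic tool for studying them. Let $H_k$ be the normalized Hecke basis of cusp forms of level 1 and even weight $k$, and put
$$M_r(k)=\sumh_{f\in H_k}L_f(\hf)^r,$$
where the superscript denotes the harmonic weight $2\pi^2/((k-1)L(1,\mathrm{sym}^2f))$.

The recipe of \cite{CFKRS} predicts all the main terms of $M_r(k)$ and of its shifted version. To state it, set $x_k=\frac{k-1}{4\pi}$ and $Z_f(\alpha)=x_k^\alpha L_f(\hf+\alpha)$. By the functional equation and Stirling's formula,
\begin{equation}\label{fe}
Z_f(-\alpha)=i^kZ_f(\alpha)\big(1+O(k^{-2})\big),
\end{equation}
with polynomial dependence on $\Im\alpha$. For $\alpha\in\mathbb C^r$ let
$$G(\alpha)=\prod_p\frac2\pi\int_0^\pi\prod_{j=1}^r\Big(1-\frac{2\cos\theta}{p^{1/2+\alpha_j}}+\frac1{p^{1+2\alpha_j}}\Big)^{-1}\sin^2\theta\,d\theta .$$
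This is $\prod_{i<j}\zeta(1+\alpha_i+\alpha_j)$ times an Euler product that converges absolutely for $\Re\alpha_j>-\frac14$. Given $V\subset\{1,\dots,r\}$, let $\alpha^V$ be $\alpha$ with the signs changed at the indices in $V$, and let $\ell_V=\sum_j\alpha_j^V$. The prediction for $\sum^h_f\prod_jZ_f(\alpha_j)$ is the holomorphic function
$$R_k(\alpha)=\sum_Vi^{|V|k}x_k^{\ell_V}G(\alpha^V).$$
The terms with $|V|=\ell$ are called the $\ell$-swap terms.

According to the heuristic of Conrey and Keating \cite{CK}, the $\ell$-swap terms are produced by the Dirichlet coefficients of $\prod_jL_f(s+\alpha_j)$ beyond $k^{2\ell}$. Conrey and Fazzari \cite{CF} confirmed the 0-swap and 1-swap terms for all $r$, on average over $k\asymp K$ and under the Generalized Lindel\"of Hypothesis, by treating polynomials of length $X\le K^{4-\eps}$; see \cite{BT,CR} for other families. Their range stops where the 2-swap terms begin. Since the approximate functional equation for the $r$-th moment has length $K^r$, the fifth moment is the first one that requires going well past this point.

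The fourth moment is governed by the formula of Kuznetsov and Motohashi \cite{Mo2}. For the fifth, K\i ral and Young \cite{KY} and Blomer and Khan \cite{BK} proved upper bounds in the level aspect (see also \cite{Ya}). In our family Khan \cite{Kh} showed that the average of $M_5(k)$ is $O(K^{7/32+\eps})$, and $O(K^\eps)$ under Selberg's eigenvalue conjecture. We prove the whole prediction, without any hypothesis.

\begin{thm}\label{thm}
Let $a\in\{0,2\}$ and let $h$ be smooth with compact support in $(0,\infty)$. Then, as $K\to\infty$,
$$\frac1K\sum_{k\equiv a\,(4)}h\Big(\frac{k-1}K\Big)\bigg(\sumh_{f\in H_k}\prod_{j=1}^5Z_f(\alpha_j)-R_k(\alpha)\bigg)\longrightarrow0,$$
uniformly for $\alpha$ in compact subsets of the tube $|\Re\alpha_j|<\frac1{200}$.
\end{thm}

\begin{cor}\label{cor1}
Let $P_{10}$ be the polynomial of degree $10$ with $R_k(0)=P_{10}(\log x_k)$ for $k\equiv0\,(4)$. Then
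$$\frac1K\sum_{k\equiv0\,(4)}h\Big(\frac{k-1}K\Big)\big(M_5(k)-P_{10}(\log x_k)\big)\longrightarrow0 .$$
\end{cor}

\begin{cor}\label{cor2}
Let $\psi\in C_c^\infty(0,\infty)$ have Mellin transform $\tilde\psi$, and let $\alpha_j\ll1/\log K$. Uniformly for all $X>0$,
\begin{multline*}
\frac1K\sum_{k\equiv0\,(4)}h\Big(\frac{k-1}K\Big)\sumh_{f\in H_k}\sum_{n_1,\dots,n_5}\psi\Big(\frac{n_1\cdots n_5}X\Big)\prod_{j=1}^5\frac{\lambda_f(n_j)}{n_j^{1/2+\alpha_j}}\\
=\frac1K\sum_{k\equiv0\,(4)}h\Big(\frac{k-1}K\Big)\frac1{2\pi i}\int_{(0)}\tilde\psi(z)X^z\,\frac{R_k(\alpha_1+z,\dots,\alpha_5+z)}{x_k^{\alpha_1+\dots+\alpha_5+5z}}\,dz+o(1).
\end{multline*}
\end{cor}

Thus for five shifts the untwisted formula of \cite{CF} holds unconditionally and for every length, once all the swaps are included. The error $o(1)$ is essential: for generic fixed imaginary shifts each of the 32 terms has size $\asymp1$, so even a bounded error would detect none of them. Our proof gives no rate, so the power saving conjectured in \cite{CFKRS} remains open, as does the case $r\ge6$.

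The proof is organized as follows. We apply to the moment a differential operator in $\log K$ that annihilates the predicted terms, and call the result $E$. Removing main terms by zeros of a test function is a device used in \cite{KY,Kh}. After the preparations of Sections \ref{S2} and \ref{S3}, Section \ref{S4} expresses $E$ through fourth moments of all levels up to $K$; this is a version, with five shifts, of the reciprocity in \cite{KY,BK,Kh}. Section \ref{S5} proves that $E$ is bounded in a fixed tube. There we handle exceptional eigenvalues by the level switching of Deshouillers and Iwaniec \cite{DI} (see also \cite{Pa}), run as an induction without logarithmic losses in the spirit of Li \cite{Li}. Section \ref{S6} shows that $E\to0$. By Montel's theorem it is enough to consider well separated shifts, and for these we adapt Harper's better than square-root cancellation \cite{Ha}, which was carried over to Hecke eigenvalues in \cite{HLW,XZ}. Section \ref{S7} recovers the swap terms.

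We write $\br x=2+|x|$ and $[ds]=ds/2\pi i$ in each variable. The letter $C$ denotes absolute constants and $A$ an arbitrary one. We let $\mathcal G$ be the space of entire functions that decay rapidly in every vertical tube with bounded base, and $\|\cdot\|$ a suitable seminorm on $\mathcal G$ or on the Schwartz space. Once its support is fixed, $h$ enters implied constants only through finitely many derivatives.

\section{Convolutions of modular coefficients}\label{S2}

Let $\lambda(p)$ be independent Sato--Tate random variables, extended to all integers by the Hecke relations, so that the $\lambda(n)$ are orthonormal. Put $L_p(s)=(1-\lambda(p)p^{-s}+p^{-2s})^{-1}$ and $L=\prod_pL_p$. The Hecke relations and Ramanujan's identity give
\begin{gather}
L(s_1)L(s_2)=\zeta(s_1+s_2)\sum_{n_1,n_2}\lambda(n_1n_2)n_1^{-s_1}n_2^{-s_2},\label{two}\\
\E\prod_{j=1}^4L_p(s_j)=\zeta_p(s_1+\dots+s_4)^{-1}\prod_{i<j}\zeta_p(s_i+s_j).\label{four}
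\end{gather}
Write $\prod_{j=3}^5L(\hf+\alpha_j)=\sum_N\lambda(N)F(N)N^{-1/2}$. This identity and \eqref{two} also hold for each $f\in H_k$. By \eqref{four},
\begin{equation}\label{F}
\sum_N\frac{F(N)}{N^s}=\prod_{3\le i<j\le5}\zeta(1+\alpha_i+\alpha_j)\cdot\frac{\zeta(s+\alpha_3)\zeta(s+\alpha_4)\zeta(s+\alpha_5)}{\zeta(1+s+\alpha_3+\alpha_4+\alpha_5)}.
\end{equation}
Let $r_c(n)$ be the Ramanujan sum, and let $\zeta^{(q)}$ be $\zeta$ without its factors at $p\mid q$.

\begin{lemma}\label{ram}
Let $\Re\alpha_3\ge0$ and $\Re\alpha_4,\Re\alpha_5>1+\Re\alpha_3$. For $n\in\mathbb Z$ put
$$F^*(n)=\sum_{q}W(q)\sum_{q\mid c}\frac{r_c(n)}{c^{1+\alpha_4-\alpha_3}},$$
where
$$W(q)=\frac{\zeta(1+\alpha_5+\alpha_4)}{q^{\alpha_5-\alpha_4}\,\zeta^{(q)}(2+\alpha_4+\alpha_5)}\prod_\pm\zeta^{(q)}(1+\alpha_4\pm\alpha_3)\zeta(1+\alpha_5\pm\alpha_3).$$
Then $F^*(n)=|n|^{\alpha_3}F(|n|)$ for $n\ne0$.
\end{lemma}

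\begin{proof}
Apart from the first product in \eqref{F}, $N^{\alpha_3}F(N)$ equals $\sum_{m\mid N}\gamma(m)$, where $\gamma$ is multiplicative and
$$R(x)=\sum_j\gamma(p^j)x^j=\frac{1-\delta x}{(1-ax)(1-bx)},$$
with $a=p^{\alpha_3-\alpha_5}$, $b=p^{\alpha_3-\alpha_4}$, $\delta=p^{-1-\alpha_4-\alpha_5}$. Since $1_{m\mid N}=m^{-1}\sum_{c\mid m}r_c(N)$, this sum is $\sum_c\omega(c)r_c(N)/c$ with $\omega(c)=\sum_m\gamma(cm)/m$. The local generating function of $\omega$ is
$$\frac{xR(x)-p^{-1}R(p^{-1})}{x-p^{-1}}=\frac{1-\delta/p-x\big(\delta+ab/p-\delta(a+b)/p\big)}{(1-ax)(1-bx)(1-a/p)(1-b/p)}.$$
Multiply by $(1-bx)(1-a/p)(1-b/p)$ and replace $x$ by $x/b$. The constant term is $1-\delta/p$, and the coefficient of $x^j$ for $j\ge1$ is $(a/b)^j(1-\delta/a)(1-b/p)$. This gives the stated $W(q)$.
\end{proof}

We separate variables with wave packets. Fix a real $\eta\in C_c^\infty(0,1)$ with $\|\eta\|_2=1$, and let $\hat\eta(s)=\int\eta(y)e^{-sy}dy$. For $u,t\in\mathbb R^n$ put $\pk_{u,t}(s)=\prod_j\hat\eta(s_j-it_j)e^{u_js_j}$. By Fourier inversion, every Schwartz function $w$ on $(i\mathbb R)^n$ satisfies
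\begin{equation}\label{packet}
w=\iint c(u,t)\,\pk_{u,t}\,du\,dt,\qquad c(u,t)=(2\pi)^{-n}\int_{(0)}w(s)\pk_{u,-t}(-s)[ds].
\end{equation}
For $w\in\mathcal G(\mathbb C^2)$ let $w_u(\beta)=w(\beta)e^{u\cdot\beta}$ and
$$a_w(n)=\int_{(0)}(\beta_1-\beta_2)^2w(\beta)\sum_{n_1n_2=n}n_1^{-1/2-\beta_1}n_2^{-1/2-\beta_2}[d\beta].$$
If $w$ is a polynomial times $\pk_{u,t}$, then $a_w$ is supported in $[N/8,N]$, where $N=e^{u_1+u_2}$ is called the length. We also write $P=\prod_{p\le y}p$, $L_y=\prod_{p\le y}L_p$ and $v_y=\prod_{p\le y}(1-1/p)$.

\begin{lemma}\label{l2}
We have $\|a_{w_u}\|_2\ll\|w\|$ uniformly in $u$. If $\Phi\ge0$ is a continuous function of $(\lambda(p))_{p\le y}$, then, with an absolute implied constant,
$$\limsup_{u_1=u_2\to\infty}\E\,\Phi\Big|\sum_na_{w_u}(n)\lambda(n)\Big|^2\ll v_y^2\int_{\mathbb R^2}|w(it)|^2\br t^C\,\E\,\Phi\prod_{j=1}^2|L_y(\hf+it_j)|^2\,dt .$$
\end{lemma}

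\begin{proof}
By \eqref{two} and \eqref{four}, the expectation on the left is the integral over $\Re\beta_j=0$, $\Re\beta'_j=\eps$ of
$$w(\beta)\overline{w(\overline{\beta'})}e^{u\cdot(\beta+\beta')}(\beta_1-\beta_2)^2(\beta_1'-\beta_2')^2\,\Xi(\beta,\beta')\prod_{i,j}\zeta^{(P)}(1+\beta_i+\beta_j'),$$
where, with $\zeta_P=\zeta/\zeta^{(P)}$,
$$\Xi=\frac{\E\,\Phi\prod_jL_y(\hf+\beta_j)L_y(\hf+\beta_j')}{\zeta_P(1+\beta_1+\beta_2)\zeta_P(1+\beta_1'+\beta_2')\zeta^{(P)}(2+\beta_1+\beta_2+\beta_1'+\beta_2')}.$$
We separate the poles by Cauchy's identity
$$\frac{(\beta_1-\beta_2)(\beta_1'-\beta_2')}{\prod_{i,j}(\beta_i+\beta_j')}=\frac1{(\beta_1+\beta_1')(\beta_2+\beta_2')}-\frac1{(\beta_1+\beta_2')(\beta_2+\beta_1')}.$$
For the first claim take $P=\Phi=1$ and write $1/s=\int_0^\infty e^{-sx}dx$. Each of the two terms becomes the integral of a Schwartz function independent of $u$ over a part of an affine plane, and so is $O(\|w\|)$.

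For the second claim move to $\Re\beta_j'=-\frac1{10}$. In the limit only the double residues at $\beta'=-(\beta_1,\beta_2)$ and $\beta'=-(\beta_2,\beta_1)$ remain. They satisfy the stated bound, since the prime number theorem gives $\zeta_P(1+it)^{-1}\ll\br t$ uniformly in $y$.
\end{proof}

\section{Dirichlet polynomials of arbitrary level}\label{S3}

We use the Kuznetsov formula as in \cite[Section 3]{BK}. Let $\mathcal B(q)$ be an orthonormal Hecke basis of Maass cusp forms and Eisenstein series for $\Gamma_0(q)$; sums over it include the integral over the continuous spectrum. A form $\varphi$ has spectral parameter $t_\varphi$, parity $\epsilon_\varphi$ and normalized Fourier coefficients $\rho_\varphi(n)$, which we take real for cusp forms. We have $\theta_\varphi=|\Im t_\varphi|\le\frac7{64}$ by \cite{KS}, and $\varphi$ is exceptional if $\theta_\varphi>0$. Put $\varphi[a]=\sum_na(n)\rho_\varphi(n)$ and
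$$\mathcal S_q^\pm(a,b;\phi)=\sum_{q\mid c}\frac1c\sum_{m,n}a(m)\overline{b(n)}S(m,\pm n;c)\,\phi\Big(\frac{\sqrt{mn}}c\Big).$$
If $\phi(x)=\int\hat\phi(z)x^z[dz]$ and $x^j\phi^{(j)}(x)\ll\min(x,x^{-3/2})$ for $j\le3$, then
\begin{equation}\label{kuz}
\mathcal S_q^\pm(a,b;\phi)=\sum_{\varphi\in\mathcal B(q)}\epsilon_\varphi^{(1\mp1)/2}\phi^\pm(t_\varphi)\varphi[a]\overline{\varphi[b]}+1_{\pm=+}\sum_{\varphi\text{ hol.}}\phi^{\rm hol}(k_\varphi)\varphi[a]\overline{\varphi[b]}.
\end{equation}
Here $\phi^+(t)$, $\phi^-(t)$, $\phi^{\rm hol}(k)$ are the integrals over $\Re z=\hf$ of $\hat\phi(z)(2\pi)^{-z}[dz]$ against
$$\cos(\tfrac{\pi z}2)\prod_\pm\Gamma(\tfrac z2\pm it),\qquad\cosh(\pi t)\prod_\pm\Gamma(\tfrac z2\pm it),\qquad\pi i^k\frac{\Gamma(\frac{k-1+z}2)}{\Gamma(\frac{k+1-z}2)}$$
respectively. For $q=1$ the holomorphic forms of weight $k$ are summed with $\frac{k-1}{2\pi^2}\sum^h$. For $a$ supported in $[1,N]$, the large sieve \cite[Theorem 2]{DI} gives
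\begin{equation}\label{DI}
\sum_{\varphi\text{ hol.},\,k_\varphi\le T}|\varphi[a]|^2\ll N^\eps(T^2+N/q)\|a\|_2^2 .
\end{equation}

We fix a large absolute integer $J$, then a large even $B_0$ in terms of $J$, then a large odd $B$ in terms of $B_0$. Let
$$h_0(t)=(t^2+(J+1)^2)^{-J-B_0/2}\prod_{j=1}^J\big(t^2+(j-\hf)^2\big),$$
so that $h_0(t_\varphi)\asymp\br{t_\varphi}^{-B_0}$. The Kuznetsov formula in the other direction reads
\begin{equation}\label{forward}
\sum_{\varphi\in\mathcal B(q)}h_0(t_\varphi)\varphi[a]\overline{\varphi[b]}=c_0\sum_na(n)\overline{b(n)}+\mathcal S_q^+(a,b;\phi_0),
\end{equation}
where $\phi_0(x)$ is a constant multiple of $\int_{\mathbb R}J_{2it}(4\pi x)h_0(t)t\,dt/\cosh\pi t$. Move this integral to $\Im t=-J$, insert the Mellin transform of $J_{2it}$ and apply Stirling's formula. This shows that $\hat\phi_0(z)$ is holomorphic and $O(\br z^{-\Re z-1})$ for $0<\Re z<2J$.

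\begin{lemma}\label{ls}
If $a$ is supported in $[1,N]$, then
$$\sum_{\varphi\in\mathcal B(q)}\br{t_\varphi}^{-B_0}|\varphi[a]|^2\ll(1+N/q)\|a\|_2^2 .$$
\end{lemma}

\begin{proof}
Let $N\le q$. Use \eqref{forward}, separate variables on $\Re z=2$, and apply the classical bound $|\sum_{m,n\le N}a_mb_nS(m,n;c)|\le(c+N)\|a\|_2\|b\|_2$. The Kloosterman term is $\ll\|a\|_2^2\sum_{q\mid c}N^2/c^2\ll\|a\|_2^2$. If $N>q$, we use Iwaniec's trick of regarding the forms as having level $2^jq\in[N,2N)$. This costs the index of the subgroup, which is $O(N/q)$.
\end{proof}

\begin{lemma}\label{tr}
Let $\hat\phi(z)=zg(z)Y^z$ with $g\in\mathcal G$ and $Y>0$. Then
\begin{align*}
\phi^\pm(t_\varphi)&=1_{\theta_\varphi>0}\,\gamma(\theta_\varphi)g(2\theta_\varphi)Y^{2\theta_\varphi}+O\big(\|g\|(1+Y^{-B})\br{t_\varphi}^{-B}\big),\\
\phi^{\rm hol}(k)&\ll\|g\|(Y^{-1/2}+Y^{-B})k^{-B},
\end{align*}
where $\gamma(\theta)=2(2\pi)^{-2\theta}\Gamma(1+2\theta)\cos\pi\theta\asymp1$.
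\end{lemma}

\begin{proof}
Move the contour to $\Re z=-\hf$ for bounded $t$ or $k$, and to $\Re z=-B$ otherwise. The residue at $z=2it$ is $2\Gamma(1+2it)\cosh(\pi t)g(2it)(Y/2\pi)^{2it}$, which is regular at $t=0$. For large real $t$, all the residues at $z=\pm2it-2j$ decay rapidly. Stirling's formula bounds the remaining integrals.
\end{proof}

We choose the bases as in \cite[Section 5]{BM} for cusp forms and \cite[Section 8]{Yo} for Eisenstein series. Thus each newform $\varphi_0$ of level $q_0$ gives $\tau(l)$ forms $\varphi$ of level $q=q_0l$, with
$$\rho_\varphi(n)=l^{-1/2}\sum_{\delta\mid l}c_\varphi(\delta)\delta^{1/2}\rho_{\varphi_0}(n/\delta),\qquad c_\varphi(\delta)\ll l^\eps,$$
and $\rho_{\varphi_0}(1)\ll q_0^{-1/2}(q_0\br{t_\varphi})^\eps$. An Eisenstein newform has $L$-function $L(s+it,\chi)L(s-it,\bar\chi)$, where $\chi$ is primitive of conductor $\sqrt{q_0}$. Let
$$\mathcal L_\varphi(\beta)=\sum_{n_1,n_2}\rho_\varphi(n_1n_2)n_1^{-1/2-\beta_1}n_2^{-1/2-\beta_2}.$$
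Comparing Euler factors at the primes dividing $l$, we get
\begin{equation}\label{old}
\mathcal L_\varphi=\Pi_\varphi\mathcal L_{\varphi_0},\qquad\mathcal L_{\varphi_0}(\beta)=\rho_{\varphi_0}(1)\frac{L(\hf+\beta_1,\varphi_0)L(\hf+\beta_2,\varphi_0)}{\zeta^{(q_0)}(1+\beta_1+\beta_2)},
\end{equation}
where $\Pi_\varphi$ is holomorphic and $O(l^{-1/2+3\eps})$ for $\Re\beta_j\ge-\eps$. For a cusp form we may therefore define
\begin{equation}\label{defw}
\varphi[w]=\int_{(0)}(\beta_1-\beta_2)^2w(\beta)\mathcal L_\varphi(\beta)[d\beta]
\end{equation}
for every Schwartz function $w$. This equals $\varphi[a_w]$ when $w\in\mathcal G$.

\begin{re}\label{eis}
The integral \eqref{defw} also equals $\varphi[a_w]$ for Eisenstein series with $\chi\ne1$. If $\chi=1$, then $\varphi[a_w]$ is a signed sum of the integrals over $\Re\beta=(\hf+\eps,0)$, $(0,\hf+\eps)$ and $(0,0)$, together with double residues. Those with $\beta_1=\beta_2$ vanish. The other two are $\ll\br t^3|w(\hf\pm it,\hf\mp it)|$.
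\end{re}

\section{The Kloosterman part}\label{S4}

After rescaling $h$, we take the weight to be $h(x_k/K)$. Put $\kappa=\log K\ge0$ and
$$M(\alpha,\kappa)=\frac1K\sum_{k\text{ even}}i^kh\Big(\frac{x_k}K\Big)\sumh_{f\in H_k}\prod_{j=1}^5Z_f(\alpha_j).$$
Using \eqref{DI} with the approximate functional equation for four factors, and convexity for the fifth, we have the crude bound
\begin{equation}\label{crude}
\frac1K\sum_{k\asymp K}\sumh_{f\in H_k}\prod_j|Z_f(\alpha_j)|\ll K\br\alpha^C\qquad(|\Re\alpha_j|\le\tfrac1{20}).
\end{equation}
Let $\mathcal W$ be the group generated by permutations and even sign changes of the $\alpha_j$. It preserves the polynomials
\begin{gather*}
\Delta(\alpha)=\prod_{i<j}\prod_\pm(\alpha_i\pm\alpha_j)^2\big(1-(\alpha_i\pm\alpha_j)^2\big),\\
\mathcal P(\alpha,v)=\Delta(\alpha)\prod_j(v^2-\alpha_j^2)\prod_{|V|\text{ odd}}(v-1-\ell_V).
\end{gather*}
Our main object is $E(\alpha,\kappa)=\mathcal P(\alpha,1+\partial_\kappa)M(\alpha,\kappa)$. It is obtained from $M$ on replacing $h$ by the function $h_\alpha$ with Mellin transform $\mathcal P(\alpha,v)\tilde h(v)$. For $g\in\mathcal G(\mathbb C^5)$ and $u\in\mathbb R^5$ let
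$$\mathcal A_K(u;g)=\int_{(0)}E(\alpha,\kappa)g(\alpha)e^{u\cdot\alpha}[d\alpha].$$
This localizes the $j$-th Dirichlet series near $Ke^{u_j}$. We write $|u|=\max|u_j|$.

We introduce the coordinates
\begin{gather*}
\nu_1=\tfrac{\alpha_1-\alpha_2}2,\qquad\nu_2=\tfrac{\alpha_1+\alpha_2}2,\qquad\xi=\alpha_5-\alpha_4,\qquad z=v-\alpha_5,\\
\beta_{1,2}=\tfrac{\alpha_4+\alpha_3}2\pm\nu_1,\qquad\beta_{3,4}=\tfrac{\alpha_4-\alpha_3}2\pm\nu_2 .
\end{gather*}
Then $K^ve^{u\cdot\alpha}=K^zL^\xi\prod_jN_j^{\beta_j}$ for certain $L,N_j>0$, which satisfy
\begin{equation}\label{lengths}
L=Ke^{u_5},\qquad N_1N_2=Le^{u_4+u_3},\qquad N_3N_4=Le^{u_4-u_3}.
\end{equation}
Let $\mathcal D=z\prod_{j=1,3}(\beta_j-\beta_{j+1})^2(\beta_j+\beta_{j+1}-1)$, a factor of $\mathcal P$, and define
$$\mathcal K_d^\pm(\Omega)=\int\mathcal D\,\Omega\sum_{d\mid q}\frac1{q^\xi}\sum_{q\mid c}\sum_{n_1,\dots,n_4}\frac{S(n_1n_2,\pm n_3n_4;c)}{c^{1+z}\prod_jn_j^{(1-z)/2+\beta_j}}\,[d\beta\,d\xi\,dz],$$
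integrated over $\Re\beta_j=5$, $\Re\xi=2$, $\Re z=7$. This contour lies in the tube
$$\mathcal T:\qquad\Re\beta_j\ge0,\qquad\Re\xi\ge0,\qquad\Re z\le\hf+2\min_j\Re\beta_j .$$

\begin{prop}\label{rec}
There are fixed functions $\Theta^\pm$, holomorphic and of polynomial growth on $\mathcal T$, with the following property. If $|u|\le10\kappa$ and $u_3+u_4+u_5\le\kappa/10$, then
$$K\mathcal A_K(u;g)=\sum_\pm\sum_{d_1,d_2,d_3}\frac{\mu(d_1)\mu(d_2)}{d_1d_2d_3^2}\,\mathcal K_d^\pm\bigg(\frac{g(\alpha)\tilde h(v)\Theta^\pm K^zL^\xi\prod_jN_j^{\beta_j}}{d_3^\xi(d_1d_3)^{\beta_1+\beta_2}(d_2d_3)^{\beta_3+\beta_4}}\bigg)+O(\|g\|K^{1/5}),$$
where $d$ is the radical of $d_1d_2d_3$.
\end{prop}

\begin{proof}
\emph{Step 1.} Write $\tau_\nu(m)=\sum_{ab=m}(a/b)^\nu$. For $\Re\alpha_j=3$ apply \eqref{kuz} with $q=1$ and $\phi(x)=h_\alpha(x/K)x^{\alpha_1+\dots+\alpha_5}$ to the sequences $\zeta(1+2\nu_2)\tau_{\nu_1}(m)m^{-1/2-\nu_2}$ and $\overline{F(N)}N^{-1/2}$. Then integrate against $g(\alpha)e^{u\cdot\alpha}$.

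Moving the contour in $\phi^+(t)$ far to the right shows that $\mathcal B(1)$ contributes $O(K^{-A})$. In the holomorphic part we return to $\Re\alpha=0$. There Stirling's formula on the lines $\Re z=\pm10$ gives, for $k\ge12$,
$$\frac{k-1}{2\pi^2}\phi^{\rm hol}(k)=\frac{i^k}\pi\phi(x_k)+O\big(\br\alpha^Ck^{-2}\min(k/K,K/k)^{10}\big).$$
Define $s$ by $v=2s-1+\alpha_3+\alpha_4+\alpha_5$. By \eqref{crude},
\begin{equation}\label{start}
K\mathcal A_K(u;g)=\pi\int\mathcal P\,g\,\tilde h\,K^ve^{u\cdot\alpha}\,\mathcal Z\,[d\alpha\,dv]+O(\|g\|),
\end{equation}
where $\Re\alpha_j=3$, $\Re s=\frac32$ and
$$\mathcal Z=\zeta(1+2\nu_2)\sum_{m,N,c}\tau_{\nu_1}(m)F(N)S(m,N;c)\,m^{-s}N^{\nu_2-s}c^{2s-2-2\nu_2}.$$

\emph{Step 2.} The Estermann function $D_\nu(s,x/c)=\sum_m\tau_\nu(m)e(mx/c)m^{-s}$, with $(x,c)=1$, becomes entire on multiplication by $(s-1)^2-\nu^2$. It satisfies \cite[Lemma 3.7]{Mo}
$$D_\nu(s,x/c)=c^{1-2s}\sum_\pm G_\nu^\pm(s)D_\nu(1-s,\pm\bar x/c),$$
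where $G_\nu^+$ and $G_\nu^-$ are $2(2\pi)^{2s-2}\Gamma(1-s+\nu)\Gamma(1-s-\nu)$ times $\cos\pi\nu$ and $-\cos\pi s$ respectively. Open the Kloosterman sum and move $s$ and $\nu_2$ together two units to the left. The poles $s=1\pm\nu_1$ are cancelled by the factors of $\mathcal P$ with $V=\{1\},\{2\}$. After applying the functional equation and summing over $c$, we may replace $\mathcal Z$ by
\begin{equation}\label{triple}
\sum_\pm G^\pm_{\nu_1}(s)\sum_{a,N\ge1}\tau_{\nu_1}(a)F(N)\sigma_{-2\nu_2}(N\pm a)\,a^{s-1}N^{\nu_2-s},
\end{equation}
where $\sigma_{-2\nu_2}(0)=\zeta(2\nu_2)$.

\emph{Step 3.} We claim that \eqref{triple} may be replaced by
\begin{equation}\label{triple2}
\sum_\pm G^\pm_{\nu_1}(s)\sum_{a,b\ge1}\tau_{\nu_1}(a)\tau_{\nu_2}(b)F^*(b\mp a)\,a^{s-1}b^{-s-\alpha_3}
\end{equation}
on $\Re\nu_j=0$, $\Re s=-1$, $\Re(\alpha_3,\alpha_4,\alpha_5)=(3,10,12)$. Integrate both series term by term, noting that $\Delta$ cancels the poles of $F(N)$. Terms with $N=a$ or $b=a$ are negligible, as we see by moving $s$ far to the left.

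In any other term of \eqref{triple}, move to $\Re\nu_j=0$, $\Re s=-A_1$ and $\Re\alpha_3=\Re\alpha_4=\Re\alpha_5=A_2$, with arbitrary $A_1,A_2\ge0$. Its contribution is
$$\ll\|g\|\frac{(aN)^\eps}{Ka}\Big(\frac N{aK^2}\Big)^{A_1}\Big(\frac XN\Big)^{A_2},\qquad X=K^3e^{u_3+u_4+u_5}\le K^{31/10}.$$
The same holds for \eqref{triple2} with $b$ in place of $N$. So only $N\ll XK^\eps$ and $a\ll NK^{\eps-2}$ matter. In this range the terms corresponding under $b=N\pm a$ differ by the factor $(N/b)^{\nu_2-s-\alpha_3}$. On $A_1=A_2=0$ this is $1+O(\br{\nu_2-s-\alpha_3}a/N)$. The total error is therefore $O(\|g\|XK^{\eps-3})$, which is acceptable.

\emph{Step 4.} Insert the definition of $F^*$ in \eqref{triple2} and open the Ramanujan sum. The sum over $b$ is $D_{\nu_2}(s+\alpha_3,x/c)$. Move to $\Re\alpha_3=0$; the poles are cancelled by the factors of $\mathcal P$ with $V=\{3\},\{1,2,3\}$. We are now on the contour defining $\mathcal K_d^\pm$, and the functional equation turns \eqref{triple2} into
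$$\sum_\pm\Gamma^\pm\sum_qW(q)\sum_{q\mid c}\sum_{n_1,\dots,n_4}\frac{S(n_1n_2,\pm n_3n_4;c)}{c^{1+z}\prod_jn_j^{(1-z)/2+\beta_j}},$$
where $\Gamma^\pm=G^+_{\nu_1}(s)G^\mp_{\nu_2}(s+\alpha_3)+G^-_{\nu_1}(s)G^\pm_{\nu_2}(s+\alpha_3)$. Finally,
$$\frac{W(q)}{W(1)}=q^{-\xi}\sum_{d_1,d_2\mid q}\ \sum_{d_3\mid q^\infty}\frac{\mu(d_1)\mu(d_2)}{d_1^{1+\beta_1+\beta_2}d_2^{1+\beta_3+\beta_4}d_3^{2+\xi+\beta_1+\dots+\beta_4}}.$$
This gives the formula, with $\Theta^\pm$ a constant multiple of $\mathcal P\,\Gamma^\pm W(1)/\mathcal D$. The gamma factors in $\Gamma^\pm$ are $\Gamma(\frac{1-z}2+\beta_j)$, and the poles of $W(1)$ in $\mathcal T$ are cancelled by $\mathcal P/\mathcal D$. So $\Theta^\pm$ is holomorphic on $\mathcal T$.
\end{proof}

We now make this formula spectral. Expand $g\tilde h\Theta^\pm$ by \eqref{packet} in the six variables $(\beta,\xi,z)$. Shifting contours inside $\mathcal T$ gives $c(y,\tau)\ll\|g\|\br y^{-A}\br\tau^{-A}e^{-p\cdot y}$ for every real point $p\in\mathcal T$. In particular the expansion is valid on $\mathcal T$, and with $y^\pm=\max(\pm y,0)$,
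\begin{equation}\label{weights}
c(y,\tau)\ll\|g\|\br y^{-A}\br\tau^{-A}\exp\big(-A(y_1^++\dots+y_5^++y_6^-)-\hf y_6^+\big).
\end{equation}
A single packet contributes
\begin{equation}\label{piece}
\sum_{d\mid q}\eta\Big(\log\frac Qq\Big)\Big(\frac Qq\Big)^{i\tau_5}\mathcal S_q^\pm(a_w,\overline{a_{w'}};\phi),\qquad\hat\phi(z)=z\hat\eta(z-i\tau_6)Y^z,
\end{equation}
where $Q=Le^{y_5}/d_3$ and $Y=Ke^{y_6}$. Each of $w,w'$ is $\beta_1+\beta_2-1$ times a packet. Their lengths are at most $N_1N_2e^{y_1+y_2}$ and $N_3N_4e^{y_3+y_4}$.

\section{The contribution from the exceptional spectrum}\label{S5}

The following estimate replaces Selberg's conjecture. It is uniform in the length and loses no logarithm.

\begin{prop}\label{cusp}
For all $Q,d\ge1$, all $u\in\mathbb R^2$ and every Schwartz function $w$,
$$\sum_{\substack{q\le Q\\d\mid q}}\ \sum_{\substack{\varphi\in\mathcal B(q)\\ \rm cuspidal}}\br{t_\varphi}^{-B}Q^{2\theta_\varphi}|\varphi[w_u]|^2\ll Qd^{-1/4}\|w\|^2 .$$
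\end{prop}

By \eqref{packet} it is enough to treat $w_u=\pk_{u,t}$, with polynomial dependence on $t$. We first use the functional equation to shorten the packets.

\begin{lemma}\label{reset}
Given $u,t$ and $R\ge1$, there is a positive measure $\mathfrak m$ on pairs $(u',t')$ such that
$$\int(1+e^{u_1'+u_2'}/R)^2\br{t'}^Ad\mathfrak m\ll_A\br t^{A+C}$$
and, for every Maass cusp form $\varphi\in\mathcal B(q_0l)$ whose newform has level $q_0\in(R/2,R]$,
$$|\varphi[\pk_{u,t}]|^2\ll l^{-1+\eps}\sigma_{-9/10}(q_0)\br{t_\varphi}^C\int|\varphi_0[\pk_{u',t'}]|^2d\mathfrak m .$$
\end{lemma}

\begin{proof}
Put
$$\Upsilon(\beta)=(\beta_1+\beta_2)\zeta^{(q_0)}(1+\beta_1+\beta_2)\prod_{j=1}^2L_\infty(\hf+\beta_j,\varphi_0)\big(\cos\tfrac{\pi\beta_j}2+\cosh\tfrac{\pi t_\varphi}2\big).$$
Then $\Lambda=\Upsilon\mathcal L_{\varphi_0}$ satisfies $\Lambda(-\beta)=-q_0^{\beta_1+\beta_2}\Lambda(\beta)$. By Stirling's formula, $\Upsilon$ on $0\le\Re\beta_j\le4$ and $\Upsilon^{-1}$ on $\Re\beta=0$ are
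$$\ll(\br\beta\br{t_\varphi})^C\sigma_{-9/10}(q_0)^{1/4},$$
and so are their derivatives of order at most three. Define $\Lambda[w]$ as in \eqref{defw}.

By \eqref{old}, $\varphi[\pk_{u,t}]=\Lambda[\Pi_\varphi\Upsilon^{-1}\pk_{u,t}]$. Expand the argument in packets $\pk_{u'',t''}$. Apart from the factors depending on $\varphi$, the coefficients are $\ll\br t^C\br{u-u''}^{-3}\br{t-t''}^{-A}$.

If the length $N''$ of a packet exceeds $R$, apply the functional equation. It replaces the packet by
$$-(q_0/R)^{\beta_1+\beta_2}\prod_j\hat\eta(-\beta_j-it_j'')e^{(\log R-u_j'')\beta_j},$$
whose length is $R^2/N''<R$. In either case, write $\Lambda[w]=\varphi_0[\Upsilon w]$ and expand $\Upsilon w$ in packets $\pk_{u',t'}$. The coefficients satisfy a bound of the same kind, centred at frequency $\pm t''$. Moving to $\Re\beta_j=4$ gains the further factor $\min(1,Re^{-u_1'-u_2'})^4$. These majorants do not depend on $\varphi$, so the Cauchy--Schwarz inequality finishes the proof.
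\end{proof}

\begin{proof}[Proof of Proposition \ref{cusp}]
By Lemmas \ref{reset}, \ref{ls} and \ref{l2}, the non-exceptional forms of level $q$ contribute
$$\ll\br t^C\sum_{l\mid q}l^{-1+\eps}\sigma_{-9/10}(q/l).$$
The sum of this over $q$ is $O(\br t^CQd^{-1+\eps})$.

For the exceptional forms put
$$X_d(Q,Y;u,t)=\sum_{q\le Q,\ d\mid q}\ \sum_{\theta_\varphi>0}Y^{2\theta_\varphi}|\varphi[\pk_{u,t}]|^2,$$
and let $X_d^*$ be the part with $q>Q/2$. From now on fix one value of $C$, large enough for Lemma \ref{reset} and for the bounds on non-exceptional terms below. For a given $Q_0$, let $T$ be the least number such that
$$X_d(Q,Q;u,t)\le TQd^{-1/4}\br t^{3C}\qquad\text{for all }d,u,t\text{ and }Q\le Q_0 .$$
It is finite by \eqref{defw}, because only finitely many forms occur. We must bound $T$ independently of $Q_0$.

Let $a=a_{\pk_{u,t}}$ have length $N$, and let $H\ge100$. Set $\mathfrak n=1+N/Q$ and $Y=Q/(H^2d\mathfrak n)$. We claim that
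\begin{equation}\label{switch}
X_d^*(Q,Y;u,t)\ll(Hd\mathfrak n)^\eps Q\big(\mathfrak nd^{-1}\br t^C+TH^{-1}d^{-1/4}\br t^{3C}\big).
\end{equation}
If $Y<1$, this follows from Lemma \ref{ls}, so let $Y\ge1$.

Fix a non-zero smooth $\phi_1\ge0$ supported in $[1,2]$. Choose a smooth $\psi\ge0$ supported in $[\frac1{2H},2]$, with $y^j\psi^{(j)}(y)\ll_j1$, such that $\psi'\le0$ on $[\frac1H,2]$ and $\psi'\le-\frac1{10}$ on $[\hf,1]$. Put
$$U(y,x)=\iint z(z+\xi)\tilde\psi(\xi)\tilde\phi_1(z)y^{-\xi}x^{-z}[d\xi\,dz],$$
which is supported in $[\frac1{2H},2]\times[1,2]$. Writing $c=dc_1c_2$, consider
$$\Sigma=\sum_{c_1,c_2}\frac1c\sum_{m,n}a(m)\overline{a(n)}S(m,n;c)\,U\Big(\frac{dc_1}Q,\frac c{Y\sqrt{mn}}\Big).$$
We evaluate $\Sigma$ in two ways.

First fix $c_1$ and apply \eqref{kuz} at level $q=dc_1$. By Lemma \ref{tr}, an exceptional form has weight
$$\gamma(\theta)\tilde\phi_1(2\theta)\big(2\theta\psi(y)-y\psi'(y)\big)Y^{2\theta},\qquad y=q/Q .$$
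This is non-negative for $y\ge1/H$ and $\gg Y^{2\theta}$ for $\hf<y\le1$. The levels with $y<1/H$ contribute $O(X_d(Q/H,Y;u,t))$. As $Y\le Q/H$, the second term of \eqref{switch} covers this. By Lemma \ref{ls} and \eqref{DI}, everything else is
$$\ll\br t^C(1+Y^{-1/2}N^\eps)\sum_q(1+N/q).$$
The last sum is $\ll\mathfrak nQd^{-1}\log H$, and $N\le H^2d\mathfrak n^2Y$. So the first term of \eqref{switch} covers this.

Next fix $c_2$ and work at level $dc_2$. The support of $U$ restricts $c_2$ to
$$\frac{YN}{16Q}\le c_2\le\frac{4HYN}Q,\qquad\text{so that }dc_2\le4Q/H .$$
The two arguments of $U$ are related by $y=xY\sqrt{mn}/(c_2Q)$. Summing over this range of $c_2$, we find
$$\Sigma=\int_{(0)}\tilde\psi(\xi)\sum_{c_2}\Big(\frac{c_2Q}Y\Big)^\xi\mathcal S^+_{dc_2}\big(a(m)m^{-\xi/2},a(n)n^{\xi/2};\phi_\xi\big)[d\xi],$$
where $\hat\phi_\xi(z)=z(z-\xi)\tilde\phi_1(z-\xi)Y^z$. Lemma \ref{tr} applies again. Up to unimodular constants, the two sequences come from packets with $t$ shifted by $O(|\xi|)$. Also $\int|\tilde\psi(\xi)|\br\xi^A|d\xi|\ll_A\log H$. By Cauchy--Schwarz and the definition of $T$, the exceptional forms are covered by the second term of \eqref{switch}. The rest is covered by the first term, as before. Comparing the two evaluations proves \eqref{switch}.

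Replacing $Y$ by $Q$ in \eqref{switch} costs at most $(H^2d\mathfrak n)^{7/32}$, which gives
$$X_d^*(Q,Q;u,t)\ll\mathfrak n^2Q\big(H^{1/2}d^{-3/4}\br t^C+TH^{-1/2}\br t^{3C}\big).$$
Choose $H=H_0d^{3/4}\br t^{2C}$ and write $T'=H_0^{1/2}+H_0^{-1/2}T$. Then
$$X_d^*(Q,Q;u,t)\ll(1+N/Q)^2Qd^{-3/8}\br t^{2C}T'.$$
We insert this in Lemma \ref{reset}, opening $\sigma_{-9/10}(q_0)$ as a sum over $m\mid q_0$. Since $d\mid q_0l$, we get
\begin{align*}
X_d(Q,Q;u,t)&\ll\br t^{3C}T'\sum_{l,m}\frac{[d/(d,l),m]^{-3/8}}{l^{1-\eps}m^{9/10}}\sum_{R=2^{-j}Q/l}R\Big(\frac QR\Big)^{7/32}\\
&\ll\br t^{3C}T'Qd^{-1/4}.
\end{align*}
Hence $T\ll H_0^{1/2}+H_0^{-1/2}T$, with a constant independent of $H_0$ and $Q_0$. Taking $H_0$ large gives $T\ll1$.
\end{proof}

\begin{prop}\label{bounded}
We have $E(\alpha,\kappa)\ll\br\alpha^C$ for $|\Re\alpha_j|\le\frac1{200}$ and $\kappa\ge0$.
\end{prop}

\begin{proof}
We show that $\mathcal A_K(u;g)\ll\|g\|e^{-|u|/20}$. The claim then follows by Laplace inversion, with $g(\alpha)=\exp\sum_j(\alpha_j-it_j)^2$.

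For $|\Re\alpha_j|\le2$ we have $Z_f(\alpha_j)\ll K^2\br{\alpha_j}^4$. Hence $\mathcal A_K\ll\|g\|K^{10}e^{-2|u|}$, which suffices when $|u|\ge10\kappa$.

Now let $|u|\le10\kappa$. By \eqref{fe} and \eqref{crude}, $E$ is $\mathcal W$-invariant on $\Re\alpha=0$ up to $O(K^{-1}\br\alpha^C)$. We may therefore assume $-|u|=u_5\le u_4\le u_3\le0$. By \eqref{lengths}, this gives $N_1N_2,N_3N_4\le L\le K$.

Apply \eqref{kuz} and Lemma \ref{tr} to \eqref{piece}. We use Proposition \ref{cusp} for Maass cusp forms, Lemma \ref{ls} for Eisenstein series and \eqref{DI} for holomorphic forms. If $N$ is the larger of the two lengths, \eqref{piece} is
\begin{equation}\label{piecebound}
\ll\br\tau^C(1+Y^{-B})\Big(\frac Q{d^{1/4}}\Big(1+\frac YQ\Big)^{7/32}+\frac{Q+N}d\big(1+Y^{-1/2}N^\eps\big)\Big).
\end{equation}
Integrate this against \eqref{weights} and sum over the $d_j$. The sum converges because $d\ge\max(d_1,d_2)$. We obtain
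$$K\mathcal A_K(u;g)\ll\|g\|\big(L(K/L)^{7/32}+K^{1/5}\big)\ll\|g\|Ke^{-|u|/20}.\qedhere$$
\end{proof}

\section{The contribution from the tempered spectrum}\label{S6}

For $1\le j\le4$ let $I_j=[J+2j,J+2j+1]$ and
$$\mathcal M_j=\mathcal M_j(y)=v_y\int_{I_j}|L_y(\hf+it)|^2dt .$$
The next lemma expresses the degeneracy of critical multiplicative chaos; compare \cite{Ha,HLW,XZ}. We prove it by the size-biasing argument of Lyons \cite{Ly}.

\begin{lemma}\label{chaos}
As $y\to\infty$, $\E(\mathcal M_1\mathcal M_2\mathcal M_3\mathcal M_4)^{1/2}\to0$.
\end{lemma}

\begin{proof}
For $t_j\in I_j$ we have
$$\E\prod_j|L_p(\hf+it_j)|^2=1+\frac4p+\frac2p\sum_{i<j}\sum_\pm\cos((t_i\pm t_j)\log p)+O(p^{-3/2}).$$
So $\E\prod_j\mathcal M_j\ll1$ by the prime number theorem. By uniform integrability, it is enough to show that each $\mathcal M=\mathcal M_j$ tends to $0$ almost surely.

Let $\mathbb Q_t$ be the product probability measure with local densities $(1-1/p)|L_p(\hf+it)|^2$. The martingale $\mathcal M(y)$ is the density of $\mathbb Q=\int_{I_j}\mathbb Q_t\,dt$ on the primes up to $y$. Hence $\E\lim\mathcal M=\mathbb Q(\limsup\mathcal M<\infty)$.

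Fix $t$ inside $I_j$, and let $V_y$ be the mean of $\log|L_y(\hf+is)|^2$ over $|s-t|\le1/\log y$. Jensen's inequality gives $\mathcal M(y)\gg e^{V_y}/\log^2y$. Moreover
$$\log|L_p(\hf+is)|^2=\frac{2\lambda(p)\cos(s\log p)}{\sqrt p}+\frac{(\lambda(p)^2-2)\cos(2s\log p)}p+O(p^{-3/2}).$$
Under $\mathbb Q_t$, the mean of $\lambda(p)$ is $2p^{-1/2}\cos(t\log p)+O(p^{-3/2})$ and that of $\lambda(p)^2$ is $1+O(p^{-1/2})$. So $V_y$ is a sum of bounded independent variables, and its mean and variance are both $2\log\log y+O(1)$. The central limit theorem gives $\mathbb Q_t(\limsup\mathcal M=\infty)\ge\hf$. This is a tail event, so its probability is $1$. Thus $\E\lim\mathcal M=0$.
\end{proof}

\begin{prop}\label{small}
Let $w,w'$ be smooth and supported in $iI_1\times iI_2$ and $iI_3\times iI_4$ respectively. Let $0\le\psi\in C_c^\infty(0,\infty)$ and $u_1=u_2=\hf\log Q$. Then
$$\sum_q\psi\Big(\frac qQ\Big)\sum_{\substack{\varphi\in\mathcal B(q)\\ \rm cuspidal}}\br{t_\varphi}^{-B}\big|\varphi[w_u]\varphi[w'_u]\big|=o(Q).$$
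\end{prop}

\begin{proof}
Fix $y$ and a divisor $P_0$ of $P$. The levels with $(q,P)=P_0$ have density $\delta(P_0)=P_0^{-1}\prod_{p\mid P/P_0}(1-1/p)$.

We first evaluate a twisted second moment. Let $\omega\in\mathcal G(\mathbb C^2)$ and $a=a_{\omega_u}$, and let $r$ be composed of primes dividing $P/P_0$. Define $a'$ by $\lambda(r)\sum a(n)\lambda(n)=\sum a'(n)\lambda(n)$, so that $\lambda_\varphi(r)\varphi[a]=\varphi[a']$ at these levels. Put
$$\mathcal E(\omega)=\sup\big\{|\omega(\beta)\omega(\beta')|:\ \Re\beta_j=\Re\beta_j'=\tfrac{J+1}2,\ \Im(\beta_1+\beta_2)\le0\big\}.$$
We claim that
\begin{equation}\label{offdiag}
\limsup_{Q\to\infty}\frac1Q\Big|\sum_{(q,P)=P_0}\psi(q/Q)\,\mathcal S_q^+(a',a;\phi_0)\Big|\ll_{y,r}\mathcal E(\omega).
\end{equation}
By M\"obius inversion we may instead sum over the multiples $q$ of a fixed $d\mid P$. Write the modulus as $qc_2$ and switch levels. The sum becomes
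$$\int_{(-J)}\tilde\psi(\xi)\sum_{c_2}(c_2Q)^\xi\,\mathcal S^+_{dc_2}\big(a'(m)m^{-\xi/2},a(n)n^{-\bar\xi/2};x^\xi\phi_0(x)\big)[d\xi].$$
Apply \eqref{kuz}. By our bound for $\hat\phi_0$ and a contour shift to $\Re z\approx-J/2$, the transforms are $\ll\br\xi^J\br{t_\varphi}^{-J/4}$, and likewise with $k_\varphi$ in place of $t_\varphi$.

The Dirichlet series arising from $a'$ is $\mathcal L_{\varphi_0}(\beta_1+\xi/2,\beta_2+\xi/2)$ times a factor at the primes dividing $rdc_2$. For $\Re\beta_j\ge J/2$ this factor is holomorphic and $O_{y,r}(c_2)$. Move to $\Re\beta_j=J/2$ and use convexity and Remark \ref{eis}. The first linear form is
$$\ll_{y,r}(c_2\br{t_\varphi}\br\xi)^{C_0}Q^{J/2}\Big(O_\omega(Q^{1/3})+Q^{1/2}\sum_\pm\big|\omega\big(\tfrac{1-\xi}2\pm it_\varphi,\tfrac{1-\xi}2\mp it_\varphi\big)\big|\Big),$$
where the last term occurs only for Eisenstein series and $C_0$ does not depend on $J$. The second linear form satisfies the same bound with $\bar\xi$ in place of $\xi$. One of $1-\xi$ and $1-\bar\xi$ has non-positive imaginary part. For large $J$ all sums converge, and \eqref{offdiag} follows.

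Now let $\Phi>0$ be a continuous function of $(\lambda(p))_{p\mid P/P_0}$ on the box $|\lambda(p)|\le p+1$, which contains all Hecke eigenvalues. Choose a polynomial between $\Phi$ and $2\Phi$; it is a linear combination of the $\lambda(r)$. The diagonal term in \eqref{forward} is $c_0\,\E\,\lambda(r)|\sum a(n)\lambda(n)|^2$. We use \eqref{offdiag} and Lemma \ref{l2}, and drop the Eisenstein series by positivity. This gives
\begin{multline}\label{transfer}
\limsup_{Q\to\infty}\frac1Q\sum_{(q,P)=P_0}\psi\Big(\frac qQ\Big)\sum_{\varphi\text{ cusp.}}\br{t_\varphi}^{-B}\Phi(\lambda_\varphi)|\varphi[\omega_u]|^2\\
\ll\delta(P_0)v_y^2\int|\omega(it)|^2\br t^C\,\E\,\Phi\prod_{j=1}^2|L_y(\hf+it_j)|^2dt+O_{y,\Phi}(\mathcal E(\omega)).
\end{multline}
Take
$$\omega(\beta)=\frac n\pi\int_{\mathbb R^2}w(i\tau)e^{n(\beta_1-i\tau_1)^2+n(\beta_2-i\tau_2)^2}d\tau$$
and let $n\to\infty$. Then $\omega\to w$ in the Schwartz space, and
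$$\mathcal E(\omega)\ll n^2e^{n((J+1)^2-(J+2)^2)}\to0 .$$
Proposition \ref{cusp} lets us pass to the limit in \eqref{transfer}. With $w$ in place of $\omega$, its left side is therefore $\ll\delta(P_0)\,\E\,\Phi\mathcal M_1\mathcal M_2$, with a constant independent of $y$, $P_0$ and $\Phi$. The same holds for $w'$ with $\mathcal M_3\mathcal M_4$.

Let $\mathcal M_j'$ be $\mathcal M_j$ with the factors $L_p$, $p\mid P_0$, removed. The two agree up to a factor of at most $b(P_0)=\prod_{p\mid P_0}(1-p^{-1/2})^{-4}$. Take $\Phi=(\mathcal M_3'\mathcal M_4'/\mathcal M_1'\mathcal M_2')^{1/2}$, extended to a positive continuous function on the box, and use $|z_1z_2|\le\Phi|z_1|^2+\Phi^{-1}|z_2|^2$. After division by $Q$, the sum in the proposition has upper limit
$$\ll\sum_{P_0\mid P}\delta(P_0)b(P_0)^2\,\E(\mathcal M_1\mathcal M_2\mathcal M_3\mathcal M_4)^{1/2}.$$
The sum over $P_0$ is $\prod_{p\le y}(1+O(p^{-3/2}))\ll1$. Now let $y\to\infty$ and apply Lemma \ref{chaos}.
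\end{proof}

\begin{prop}\label{vanish}
For $|\Re\alpha_j|<\frac1{200}$ we have $E(\alpha,\kappa)\to0$ as $\kappa\to\infty$.
\end{prop}

\begin{proof}
Use $(\beta,\xi)$ as coordinates for $\alpha$, and take
$$g=g_0(\xi)e^{\beta_1^2+\dots+\beta_4^2}\,\omega(\beta_1,\beta_2)\omega'(\beta_3,\beta_4),$$
with $g_0\in\mathcal G$ and $\omega,\omega'$ Schwartz. For fixed $x\le0$ put
$$\mathcal F_K(x)=e^x\mathcal A_{Ke^x}\big((0,0,0,0,-x);g\big).$$
Proposition \ref{bounded} gives
\begin{equation}\label{decay}
\mathcal F_K(x)\ll e^x\|\omega\|\|\omega'\|.
\end{equation}

Suppose first that $\omega,\omega'\in\mathcal G$, and apply Proposition \ref{rec} with $Ke^x$ in place of $K$. Then $L=K$ and $N_j=\sqrt K$. We expand in packets as before, but keep $\omega\omega'$ outside the expansion. In \eqref{piece} the functions $w,w'$ are then multiplied by $\omega,\omega'$. The only dependence on $x$ is through $Y=Ke^{x+y_6}$.

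The holomorphic forms contribute $O(K^{1/2+\eps})$ to $K\mathcal F_K(x)$, by \eqref{DI} and Lemma \ref{tr}. For Eisenstein series the double residues of Remark \ref{eis} vanish, because of the factor $\beta_1+\beta_2-1$. By \eqref{old} and Burgess's bound $L(\hf+it,\chi)\ll\br t^Cc^{3/16+\eps}$ for conductor $c$, their contribution is
$$\ll\sum_{q\le K^{1+\eps}}\frac{K^\eps}q\Big(K^{1/2}+\sum_{c^2\mid q}c^{5/2}\Big)\ll K^{4/5}.$$
So $\mathcal F_K(x)=\mathcal C_K(x)+o(1)$, where $K\mathcal C_K(x)$ is the contribution of the Maass cusp forms. As in \eqref{piecebound}, Proposition \ref{cusp} bounds $\mathcal C_K(x)$ by Schwartz seminorms of $\omega$ and $\omega'$, uniformly in large $K$. By this and \eqref{decay}, the relation extends to all Schwartz functions $\omega,\omega'$.

Now let $\omega,\omega'$ be supported in $iI_1\times iI_2$ and $iI_3\times iI_4$. For each fixed packet and fixed $d_j$, Proposition \ref{small} shows that the $O$-term of Lemma \ref{tr} contributes $o(1)$. By dominated convergence the same is true of their total. Only the exceptional terms remain, so
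$$\mathcal F_K(x)=\int e^{2\theta x}d\mathfrak m_K(\theta)+o(1).$$
Here $\mathfrak m_K$ is a complex measure on $[0,\frac7{64}]$, independent of $x$. Its total variation is $O(1)$ by Proposition \ref{cusp}.

Let $\mathfrak m$ be a weak limit point of the $\mathfrak m_K$. By \eqref{decay}, $\int e^{2\theta x}d\mathfrak m\ll e^x$ for $x\le0$. For $\Re s<0$,
$$\int\frac{d\mathfrak m(\theta)}{2\theta-s}=\int_{-\infty}^0e^{-sx}\int e^{2\theta x}d\mathfrak m(\theta)\,dx .$$
The right side is holomorphic for $\Re s<1$ and the left side off $[0,\frac7{32}]$. So this Cauchy transform extends to an entire function vanishing at infinity. Hence $\mathfrak m=0$, and $\mathcal F_K(0)\to0$.

By Proposition \ref{bounded} and Montel's theorem, the functions $E(\cdot,\kappa)$ form a normal family. We have shown that any limit point as $\kappa\to\infty$ integrates to zero against all these $g$. It therefore vanishes on an open subset of $(i\mathbb R)^5$. Being holomorphic, it vanishes identically.
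\end{proof}

\section{The swap terms}\label{S7}

\begin{proof}[Proof of Theorem \ref{thm}]
Put $c_V(\alpha)=2\pi\tilde h(1+\ell_V)G(\alpha^V)$ and
$$D(\alpha,\kappa)=M(\alpha,\kappa)-\sum_{|V|\text{ odd}}c_V(\alpha)K^{\ell_V}.$$
The sum is $\mathcal W$-invariant and has at most simple poles along the reflecting hyperplanes $\alpha_i=\pm\alpha_j$. It is therefore holomorphic for $|\Re\alpha_j|<\frac1{200}$. We show that $D\to0$ there.

Let $\ell$ run over the 26 forms $\ell_V$ (with $|V|$ odd) and $-1\pm\alpha_j$. Put
$$D_\ell=\Delta\prod_{\ell'\ne\ell}(\partial_\kappa-\ell')D,$$
and define $M_\ell$ likewise. Then $(\partial_\kappa-\ell)D_\ell=E$, and by Lagrange interpolation
\begin{equation}\label{lagr}
\Delta D=\sum_\ell D_\ell\prod_{\ell'\ne\ell}(\ell-\ell')^{-1}.
\end{equation}
We claim that if $\Re\ell\ne0$, then
\begin{equation}\label{Dl}
D_\ell\ll\br\alpha^C|\Re\ell|^{-1}\qquad\text{and}\qquad D_\ell\to0 .
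\end{equation}
If $\Re\ell<0$, this follows from Propositions \ref{bounded} and \ref{vanish}, since
$$D_\ell(\kappa)=e^{\ell\kappa}D_\ell(0)+\int_0^\kappa e^{\ell(\kappa-y)}E(y)\,dy .$$
If $\Re\ell>0$, then $\ell=\ell_V$ for some $V$, and
$$D_\ell(\kappa)=e^{\ell\kappa}b(\alpha)-\int_\kappa^\infty e^{\ell(\kappa-y)}E(y)\,dy,\qquad b(\alpha)=D_\ell(0)+\int_0^\infty e^{-\ell y}E(y)\,dy .$$
So we must show that $b$ vanishes on $U_1=\{|\Re\alpha_j|<\frac1{200},\ \Re\ell_V>0\}$.

On $U_2=\{\Re\alpha_j^V>\hf\text{ for all }j\}$, apply \eqref{fe} to the factors with $j\in V$. All five Dirichlet series then converge absolutely, so $e^{-\ell\kappa}E$ is bounded in $\kappa$, polynomially in $\Im\alpha$. The Petersson formula gives $\sum^h_f\lambda_f(n)\to1_{n=1}$ for fixed $n$. With Deligne's bound it follows that on $U_2$
$$e^{-\ell\kappa}M_\ell\to\Delta c_V\prod_{\ell'\ne\ell}(\ell-\ell'),\qquad\text{that is,}\qquad e^{-\ell\kappa}D_\ell\to0 .$$
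Let $U$ be the convex open tube of points $(1-s)p_1+sp_2$ with $p_i\in U_i$ and $0\le s<1$. By the three lines theorem, $e^{-\ell\kappa}E$ decays exponentially in $\kappa$, locally uniformly on $U$. Also $D_\ell=M_\ell-\Delta c_VK^\ell\prod_{\ell'\ne\ell}(\ell-\ell')$ is holomorphic on $U$. Hence $b=\lim e^{-\ell\kappa}D_\ell$ is holomorphic on $U$. It vanishes on the non-empty open set $U\cap U_2$, and so on $U_1$. This proves \eqref{Dl}.

By \eqref{lagr} and \eqref{Dl}, $D\ll\br\alpha^C/|\Pi(\Re\alpha)|$ for a fixed product $\Pi$ of non-zero real affine forms. Moreover $D\to0$ wherever $\Pi(\Re\alpha)\ne0$. For small $p>0$ the function $|\Pi(\Re\alpha)|^{-p}$ is locally integrable, and $|D|^p$ is plurisubharmonic. The mean value inequality and dominated convergence now show that $D\to0$ locally uniformly. They also give
\begin{equation}\label{poly}
D\ll\br\alpha^C\qquad(|\Re\alpha_j|\le\tfrac1{400}).
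\end{equation}

By Poisson summation, with Cauchy's formula near the removable poles,
$$\frac1K\sum_{k\text{ even}}i^kh(x_k/K)R_k(\alpha)=\sum_{|V|\text{ odd}}c_VK^{\ell_V}+O(K^{-1}\br\alpha^C).$$
This proves the analogue of the theorem in which all even $k$ are summed with the sign $i^k$. Now replace $\alpha_1$ by $-\alpha_1$. By \eqref{fe}, \eqref{crude} and the identity $R_k(\alpha^{\{1\}})=i^kR_k(\alpha)$, we get the same statement without the sign. Adding and subtracting the two proves the theorem.
\end{proof}

\begin{proof}[Proof of the corollaries]
Corollary \ref{cor1} is the case $\alpha=0$. For Corollary \ref{cor2}, apply Mellin inversion to $\psi$ and move to $\Re z=0$. With $\sigma=\alpha_1+\dots+\alpha_5$,
$$\prod_jL_f(\hf+\alpha_j+z)=K^{-\sigma-5z}\Big(\frac{x_k}K\Big)^{-\sigma-5z}\prod_jZ_f(\alpha_j+z),$$
and $X^zK^{-\sigma-5z}\ll1$ uniformly in $X$. We absorb the middle factor into the weight $h$. The bound \eqref{poly} depends on only finitely many derivatives of the weight. It shows that the resulting error is $O(\br z^C)$, and that removing $(x_k/K)^{-\sigma}$ changes it by $o(1)$ for fixed $z$. By Theorem \ref{thm} the error then tends to zero for each fixed $z$. Dominated convergence completes the proof.
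\end{proof}

\begin{thebibliography}{CFKRS}
\small
\bibitem[BT]{BT} S. Baluyot and C. L. Turnage-Butterbaugh, \emph{Twisted $2k$th moments of primitive Dirichlet $L$-functions: beyond the diagonal}, arXiv:2205.00641.
\bibitem[BK]{BK} V. Blomer and R. Khan, \emph{Twisted moments of $L$-functions and spectral reciprocity}, Duke Math. J. 168 (2019).
\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of twisted modular $L$-functions}, Geom. Funct. Anal. 25 (2015).
\bibitem[CFKRS]{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem[CF]{CF} B. Conrey and A. Fazzari, \emph{Averages of long Dirichlet polynomials with modular coefficients}, arXiv:2207.12989.
\bibitem[CK]{CK} B. Conrey and J. P. Keating, \emph{Moments of zeta and correlations of divisor-sums: V}, Proc. London Math. Soc. 118 (2019).
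\bibitem[CR]{CR} B. Conrey and B. Rodgers, \emph{Averages of quadratic twists of long Dirichlet polynomials}, arXiv:2208.01783.
\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem[HLW]{HLW} J. Hamdan, S.-K. Leung and M. D. Wong, \emph{Low moments of Hecke eigenvalue sums}, arXiv:2609.15937.
\bibitem[Ha]{Ha} A. J. Harper, \emph{Moments of random multiplicative functions, I}, Forum Math. Pi 8 (2020); \emph{The typical size of character and zeta sums is $o(\sqrt x)$}, arXiv:2301.04390.
\bibitem[Kh]{Kh} R. Khan, \emph{The fifth moment of Hecke $L$-functions in the weight aspect}, arXiv:1801.02212.
\bibitem[KS]{KS} H. Kim and P. Sarnak, Appendix 2 to H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, J. Amer. Math. Soc. 16 (2003).
\bibitem[KY]{KY} E. M. K\i ral and M. P. Young, \emph{The fifth moment of modular $L$-functions}, arXiv:1701.07507.
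\bibitem[Li]{Li} X. Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024).
\bibitem[Ly]{Ly} R. Lyons, \emph{A simple path to Biggins' martingale convergence for branching random walk}, in Classical and Modern Branching Processes, Springer, 1997.
\bibitem[Mo1]{Mo} Y. Motohashi, \emph{Spectral theory of the Riemann zeta-function}, Cambridge University Press, 1997.
\bibitem[Mo2]{Mo2} Y. Motohashi, \emph{A functional equation for the spectral fourth moment of modular Hecke $L$-functions}, Bonner Math. Schriften 360 (2003).
\bibitem[Pa]{Pa} A. Pascadi, \emph{Large sieve inequalities for exceptional Maass forms and the greatest prime factor of $n^2+1$}, arXiv:2404.04239.
\bibitem[XZ]{XZ} M. W. Xu and J. Zheng, \emph{The typical size of Hecke eigenvalue sums is $o(\sqrt x)$}, arXiv:2609.14915.
\bibitem[Ya]{Ya} L. Yang, \emph{Spectral reciprocity: a Fourier-analytic approach}, arXiv:2512.03305.
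\bibitem[Yo]{Yo} M. P. Young, \emph{Explicit calculations with Eisenstein series}, J. Number Theory 199 (2019).
\end{thebibliography}

\end{document}
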